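\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Gauge theories and the sign problem]{Gauge theories attached to Hamiltonians without a sign problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite group and a $3$-cocycle are attached to every translation invariant
commuting projector Hamiltonian in the plane that satisfies TQO-2, has
non-negative Monte Carlo weights and is locally ergodic. Its ground state is shown
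to be that of the corresponding twisted gauge theory, up to a circuit of finite
depth. For stoquastic Hamiltonians, ergodicity is automatic and the cocycle is
trivial. This proves the translation invariant form of a conjecture of Hastings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section*{Introduction}

The purpose of this paper is to determine the topological phases of planar
commuting projector Hamiltonians that admit a sign-free Monte Carlo sampling by
local updates. They turn out to be the gauge theories of finite groups.

\medbreak A Hamiltonian is \emph{stoquastic} if its off-diagonal entries in a
product basis are non-positive. Hastings proved that no stoquastic commuting
projector Hamiltonian with the local indistinguishability property TQO-2 lies in
the phase of the double semion model. He conjectured that every such Hamiltonian
lies in the phase of a discrete gauge theory \cite[Section I]{H}. Later work gave
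necessary conditions for a given anyon theory to have a stoquastic realization, in
terms of its twists \cite{SGR} or its Gauss sums \cite{SYKC}. These conditions
apply beyond commuting Hamiltonians, but they presuppose a description by a
topological field theory and they do not identify the phase. Circuits to a
standard model are known for Pauli stabilizer codes on qudits of prime dimension
\cite{BDP,Ha}, and for states that satisfy the entanglement bootstrap axioms and
have a gappable boundary \cite{KR}.

Stoquasticity is more than a Monte Carlo algorithm needs: it is enough that closed
histories have non-negative weight, see \cite{KH}. Shackleton showed that all
\emph{twisted} gauge theories, the double semion among them, have Hamiltonians with
this weaker property \cite{Sh}. This raises the question of which other phases do.

\medbreak Our main results are Theorems \ref{stoq} and \ref{twisted}. They concern
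translation invariant commuting projector Hamiltonians with TQO-2. In the
stoquastic case, a circuit of finite depth carries the ground state to that of
Kitaev's model for a finite group, as Hastings predicted. If closed histories have
non-negative weight and the local updates are ergodic, the same holds with a
twisted model, and every twisted model occurs. No anyon theory, string-net
description or gapped boundary is assumed. Some homogeneity is needed in the
conjecture, since a toric code on a half-plane satisfies all the other hypotheses.
We do not treat non-commuting Hamiltonians, nor sign-free Hamiltonians whose
updates fail to be ergodic.

\medbreak The method comes from the work of Andruskiewitsch and Natale on double
groupoids \cite{AN}. They consider boxes with a horizontal and a vertical
composition, in which a corner can be filled, but not uniquely. They show that the
number of fillings, the \emph{corner function}, depends only on one vertex, and
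that dividing by it makes up for the lack of uniqueness. The \emph{core} of the
double groupoid \cite{BM} then appears as the base of the resulting quantum
groupoid.

Here the boxes are ground state configurations, and the core is the gauge group.
A weighted count of fillings again has a strong invariance property (Lemma
\ref{corner}). Dividing by its square root turns the selection of fillings into a
local unitary, and these unitaries are the gates of our circuit.

Groups of holonomies have been attached to tilings and to shifts of finite type
before \cite{CL,GP,Sc}, and ours is of the same nature. Working in turn at the
vertices, edges and faces of a coarse lattice is also a familiar scheme; compare
\cite{KR}.

\medbreak Section \ref{ham} sets out the hypotheses and introduces the corner
functions. The double groupoid and its core are studied in Section \ref{dg}. The
circuit is built in Section \ref{circ}, and the phases that it leaves behind are
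identified in Section \ref{coc}. Section \ref{ex} is devoted to examples.

\bigbreak\noindent{\bf Conventions.} Distances in $\Z^2$ are taken in the maximum
norm. We write $A^{+r}$ for the $r$-neighbourhood of $A$, and $A^+=A^{+1}$. A
\emph{plaquette} is a $2\times2$ square of sites. A \emph{disc} is a finite
connected set that meets each row and each column in an interval. Two states are
\emph{circuit equivalent} if, after adding ancillas in a product state, one is
mapped to the other by a unitary circuit of finite depth and bounded range.

\section{Hamiltonians without a sign problem}\label{ham}

\subsection{The hypotheses}

Each site of $\Z^2$ carries a Hilbert space with a finite orthonormal basis $S$.
A \emph{configuration} is an element of $S^{\Z^2}$. A \emph{commuting Hamiltonian}
is a formal sum $H=\sum_i(1-P_i)$, where the \emph{terms} $P_i$ are commuting
orthogonal projections of bounded range and all finite products of terms are
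non-zero. We always assume that the family of terms is translation invariant.

A configuration $x$ is \emph{admissible} if $\bra xP_i\ket x\ne0$ for all $i$. Let
$X$ be the set of admissible configurations. A \emph{move} at $P_i$ replaces $x$ by
a configuration $y$, equal to $x$ off the support of $P_i$, such that
$\bra yP_i\ket x\neq0$. Consider the following conditions, where $R$ is a constant.

\begin{enumerate}
\item[(T)] There is a state $\omega$ such that $PaP=\omega(a)P$ whenever $a$ is
supported on a disc $A$ and $P$ is the product of the terms supported in $A^{+R}$.

\item[(P)] All products
$\bra{x_0}P_{i_1}\ket{x_1}\bra{x_1}P_{i_2}\ket{x_2}\cdots\bra{x_{n-1}}P_{i_n}\ket{x_0}$
are non-negative.

\item[(E)] Two admissible configurations that agree outside a disc $A$ are connected
by moves at terms supported in $A^{+R}$.
\end{enumerate}

Condition (T) is TQO-2 \cite{BHM}, in the form in which it is applied in \cite{H};
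there it is required for all contractible sets. It implies that $\omega$ is the only
state with $\omega(P_i)=1$ for all $i$. We call $\omega$ the \emph{ground state}.
Condition (P) says that the weights in the series expansion of
$\operatorname{tr}\exp(\beta\sum P_i)$ are non-negative in every finite region.
Condition (E) is \emph{local ergodicity}. Finally, $H$ is \emph{stoquastic} if all
entries of all terms are non-negative; this implies (P).

\emph{From now on we assume} (T) \emph{and} (P).

\subsection{Moves}

For a finite set $\A$ of terms, let $P_\A$ be their product. For $x\in X$, write
$x\sim_\A y$ if $y$ is obtained from $x$ by a sequence of moves at terms of $\A$.
For infinite $\A$ the same notation refers to a finite sequence of moves.

\begin{lemma}\label{classes}
Let $\A$ and $\B$ be finite sets of terms.

(i) $\sim_\A$ is an equivalence relation on $X$. On the span of a class $c$, the
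operator $P_\A$ is the projection onto a unit vector $v_c$, none of whose
coordinates $v_c(x)$, $x\in c$, vanishes.

(ii) $x\sim_{\A\cup\B}y$ if and only if $x\sim_\A z\sim_\B y$ for some $z$.
\end{lemma}

\begin{proof}
By (P), the phases of the entries of finitely many terms have product $1$ around
every cycle. Hence a diagonal unitary makes all these terms non-negative at once,
and there is no cancellation in their products. By the Perron--Frobenius theorem, a
non-negative projection is a sum of projections onto non-negative vectors with
disjoint supports; compare \cite{BT}. As the terms commute and are idempotent, it
follows that for $x\in X$ we have $x\sim_\A y$ exactly when
$\bra yP_\A\ket x\ne0$. In that case
$\bra yP_iP_\A\ket x=\bra yP_\A P_i\ket x\neq0$ for every $i$, so $y\in X$. This gives
(i), and (ii) follows from $P_{\A\cup\B}=P_\B P_\A$.
\end{proof}

If $x\sim_\A y$, put $r(x,y)=v_c(y)/v_c(x)$. Every vector $\psi$ fixed by $P_\A$
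satisfies
\begin{equation}\label{ratio}
\psi(y)=r(x,y)\,\psi(x).
\end{equation}
The number $r(x,y)$ does not change when $\A$ is enlarged, and it depends only on the
restrictions of $x$ and $y$ to the sites covered by $\A$.

We may group the sites into $n\times n$ blocks, and take as new terms the products
$P_p$ of all the terms supported in a plaquette $p$ of blocks. This preserves (P).
By Lemma \ref{classes} it changes neither $X$ nor connectedness by moves. For large
$n$, conditions (T) and (E) then hold with \emph{the plaquettes that meet $A$} in
place of the terms supported in $A^{+R}$. We assume this form from now on; it
persists under further blocking.

\begin{lemma}\label{tools}
(i) \emph{(Splicing.)} If $x,y\in X$ agree on a row, on a column, or on the boundary of a
rectangle, then the configuration equal to $x$ on one side and to $y$ on the other is
admissible.

(ii) \emph{(Localization.)} If $x\sim_\A y$ and $B\subset\Z^2$, then the moves at those
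plaquettes of $\A$ that meet $B$ suffice to make $x$ agree with $y$ on $B$.

(iii) \emph{(Gluing.)} If $x,y\in X$ and $A$ is a rectangle, then moves at plaquettes
meeting $A$ make $x$ agree with $y$ on $A$.

(iv) If $H$ is stoquastic, then \emph{(E)} holds.

(v) $X$ contains a doubly periodic configuration.
\end{lemma}

\begin{proof}
Part (i) holds because no plaquette has sites on both sides. Part (ii) is Lemma
\ref{classes} (ii).

Let $A$ be a disc, and let $c,c'$ be the classes of $x,y$ for the plaquettes that meet
$A$. By (T), the pattern $y|_A$ has the same probability in $v_c$ as in $v_{c'}$, and the
latter is positive. This gives (iii). If $H$ is stoquastic, we take $v_c,v_{c'}\ge0$.
If moreover $x=y$ off $A$, the matrix unit $a$ that takes $x|_A$ to $y|_A$ satisfies
$\bra{v_{c'}}a\ket{v_c}>0$. Then (T) forces $c=c'$, which is (iv).

The set $X$ is non-empty by compactness. By (iii) and compactness, it contains a
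configuration whose rows $0$ and $2$ are equal. Repeating rows $0$ and $1$ gives an
element of $X$ of vertical period $2$. Two of its columns are equal, and repeating the
columns between them gives (v).
\end{proof}

After blocking, the configuration in (v) is constant. We denote it, and its letter,
by $0$.

\subsection{Corner functions}

\begin{definition}
Let $\A$ be a finite set of plaquettes and $D\subset X$. The \emph{corner function} of
$(\A,D)$ is
$$q_{\A,D}(x)=\sum_{y\in c\cap D}|v_c(y)|^2,\qquad x\in X,$$
where $c$ is the $\A$-class of $x$.
\end{definition}

Thus $q_{\A,D}(x)$ is the weighted number of ways to refill $x$, by moves in $\A$, so as
to land in $D$. The next lemma plays the part of the invariance of the corner
functions in \cite[Section 1]{AN}.

\begin{lemma}\label{corner}
The function $q_{\A,D}$ is invariant under the moves at $p$, if either $p\in\A$ or these
moves preserve $D$.
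\end{lemma}

\begin{proof}
The first case is clear. In the second, let $x\sim_px'$, with $\A$-classes $c,c'$. Work
in the span of the $(\A\cup\{p\})$-class of $x$. The self-adjoint operator
$P_\A1_DP_\A$ commutes with $P_p$. It has eigenvectors $v_c$ and $v_{c'}$, with
eigenvalues $q_{\A,D}(x)$ and $q_{\A,D}(x')$. Since there is no cancellation,
$\bra{v_{c'}}P_p\ket{v_c}\ne0$, so the two eigenvalues agree.
\end{proof}

\section{The double groupoid of a Hamiltonian}\label{dg}

In this section and the next we assume (T), (P) and (E).

\subsection{Strings}

A \emph{string} supported in a finite interval $I$ is an element of $X$ that vanishes
outside $I\times\Z$. It is \emph{thin} if $I$ is a point. We shall often continue a piece
of string periodically, by repeating the rows that lie between two equal rows. If
a zero column separates the supports of $x$ and $y$, their union $x\sqcup y$ is a string.

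Let $x,y$ be strings and $J$ a finite interval. Write $x\approx_Jy$ if, for every $n$,
moves inside $J\times\Z$ make $x$ agree with $y$ on the band $\Z\times[-n,n]$. By
localization only the moves that meet the band are needed. They involve only the
rows $-n-1,\dots,n+1$, so $\approx_J$ is transitive.

It is also symmetric. Indeed, match $x$ with $y$ on the rows $-n-1,\dots,n+1$. By Lemma
\ref{classes} (ii) we can perform last the moves that meet $\Z\times[-n,n]$. Applied in
reverse to $y$, these moves make it agree with $x$ on that band.

Write $x\approx y$ if $x\approx_Jy$ for some $J$, and let $G$ be the set of classes.

\begin{lemma}\label{row}
If two strings supported in $I$ agree on a row, then $x\approx_{I^+}y$.
\end{lemma}

\begin{proof}
By splicing and symmetry we may assume that $x$ and $y$ agree on all rows $t\le t_0$.
Fix $n>|t_0|$. Only the rows $|t|\le n+1$ matter, so we may also assume that both
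strings are periodic far up and far down, with a common period. Let $\sigma$ be the
upward shift by a large multiple of that period. Then $\sigma x$ differs from $x$, and
$\sigma y$ from $y$, at finitely many sites of $I\times\Z$. By (E), both changes are
achieved by moves inside $I^+\times\Z$. Moreover $\sigma x=\sigma y$ on the rows
$|t|\le n+1$. We first take $x$ to $\sigma x$. Then we apply the localized moves that make
$\sigma y$ agree with $y$ on the rows $|t|\le n$.
\end{proof}

Let $x$ be supported in $I$, and glue $0$ into $x$ on a tall rectangle $I\times[-n,n]$. On
these rows the result vanishes outside the two columns adjacent to $I$. Continue these
columns to thin strings $a$ and $b$, without changing row $0$. Lemma \ref{row} gives
\begin{equation}\label{thin}
x\approx_{I^{+2}}a\sqcup b.
\end{equation}
The class of $a\sqcup b$ is determined by two letters on row $0$. So at most $|S|^2$
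classes are supported in any given $I$, and \emph{$G$ is finite}.

Horizontal strings define a finite set $G'$ in the same way. We block once more, so
that all translations act trivially on $G$ and $G'$. From now on $d=|S|$.

\begin{lemma}\label{margin}
There is a constant $c$ such that equivalent strings supported in $I$ satisfy
$x\approx_{I^{+c}}y$.
\end{lemma}

\begin{proof}
By Lemma \ref{row}, a thin string is determined by its letter on row $0$, up to
equivalence within distance $1$. Hence there is $c_0$ such that every thin string is
equivalent to its two neighbouring translates within distance $c_0$. Enlarging $I$ by a
bounded amount, we may assume $|I|\ge c_0$. In \eqref{thin} we can then slide $b$ to the
left until its distance from $a$ is $c_0+1$. Up to translation and Lemma \ref{row}, there
are at most $d^2$ strings of this form. One bound serves for all equivalent pairs
among them.
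\end{proof}

We take $c$ large enough to serve for horizontal strings as well. Define
$[x][y]=[x\sqcup y]$, where $y$ is placed to the right of $x$, beyond a gap of more than
$2c+2$ zero columns. By Lemma \ref{margin} we can slide $y$ further to the right, and
then replace either factor by an equivalent string. So the product is well defined.
It is associative, with unit $1=[0]$. In $G'$ we multiply from bottom to top.

\begin{lemma}
$G$ and $G'$ are groups.
\end{lemma}

\begin{proof}
Glue a string $y$ into $0$ on a tall rectangle much wider than its support. As in
\eqref{thin}, we obtain thin strings $a,b$ with $[a][y][b]=1$. In a finite monoid this
makes $[y]$ invertible.
\end{proof}

\subsection{Boxes}

Let $x\in X$ vanish outside the union of a vertical and a horizontal strip. Each of its
four arms eventually coincides with a string, whose class is well defined by Lemma
\ref{row}. This gives a top and a bottom $t,b\in G$, and a left and a right side
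$l,r\in G'$. A \emph{box} is a quadruple $(l,t,b,r)$ that arises in this way.

Suppose that the right side of $x$ equals the left side of $y$. Place $y$ far to the right,
make $x$ agree with $y$ on a column in between, and splice. The result has as top and
bottom the products of the tops and of the bottoms. Thus boxes compose horizontally,
and likewise vertically. Strings give the identity boxes $(1,t,t,1)$ and $(l,1,1,l)$.

\subsection{The core}

As in \cite{BM,AN}, the \emph{core} consists of the boxes whose left side and bottom are
trivial.

\begin{lemma}\label{core}
The set $K=\{(t,r):(1,t,1,r)\text{ is a box}\}$ is the graph of an isomorphism $G\to G'$.
\end{lemma}

\begin{proof}
Let $C_1,C_2$ be the boxes given by $(t_1,r_1),(t_2,r_2)\in K$. The composition
$$\begin{Bmatrix}\operatorname{id}t_1&C_2\\ C_1&\operatorname{id}r_1\end{Bmatrix},$$
which is the product of the core in \cite{AN}, shows that $(t_1t_2,r_1r_2)\in K$. So $K$ is
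a subgroup of $G\times G'$.

Let $x$ be a string of class $t$, and glue $0$ into it on $[-n,n]\times[-n,-1]$ with $n$
large. Keep the positive rows, set the negative rows to $0$, and continue row $0$
periodically to the left and to the right. This gives a box $(l,t,1,r)$. Placing the
identity box of $l^{-1}$ below it, we get a box of the core with top $t$. Hence $K$
projects onto $G$.

Let $(t,1)\in K$. In a configuration representing this box we can make one column of each
horizontal arm vanish, and splice with $0$. The result is a string whose upper arm has
class $t$ and whose lower arm has class $1$. By Lemma \ref{row}, $t=1$. Exchanging the two
coordinates shows that $K$ projects onto $G'$, and that $(1,r)\in K$ forces $r=1$.
\end{proof}

We identify $G'$ with $G$ through $K$, and write $C(g)=(1,g,1,g)$.

\begin{prop}\label{flat}
A quadruple $(l,t,b,r)$ is a box if and only if $lt=br$. Thus the boxes form the double
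groupoid of commuting squares in $G$.
\end{prop}

\begin{proof}
Given a box, place $C(l)$ on its left, and then place $C(b)$ below. The result is
$(1,lt,1,br)$, so $lt=br$. For the converse, the proof of Lemma \ref{core}, rotated by a
half turn, gives a box with any prescribed left side $l$ and with trivial top and right
side. By the first part its bottom is $l$. Composing it horizontally with the identity box
of $l^{-1}b$ and then with $C(r)$ gives $(l,l^{-1}br,b,r)$.
\end{proof}

\section{Construction of the circuit}\label{circ}

\subsection{Statement of the result}

A \emph{connection} on a square lattice assigns an element $g_e\in G$ to each edge, the
edges being oriented rightwards and upwards. It is \emph{flat} if $lt=br$ on every face.
Equivalently $g_{vw}=s_v^{-1}s_w$ for a function $s$ on the vertices, which is unique up to
left multiplication by a constant. A \emph{gauge transformation} at $v$ multiplies $s_v$ on
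the right by an element of $G$. The ground state $\omega_G$ of Kitaev's model \cite{K} is
the unique state that is supported on flat connections and fixed by the unitaries
$\ket g\mapsto\ket{g'}$ of all gauge transformations.

\begin{theorem}\label{stoq}
Let $H$ be a translation invariant stoquastic commuting Hamiltonian on $\Z^2$ that
satisfies \emph{(T)}. Then its ground state is circuit equivalent to $\omega_G$, on a
sublattice of $\Z^2$, for a finite group $G$.
\end{theorem}

The proof occupies the rest of this section. Stoquasticity is used only at the very end.

\subsection{The coarse lattice}

Choose for each $g\in G$ a periodic vertical and a periodic horizontal string of class
$g$. Call them \emph{standard}, and take $0$ for $g=1$. Represent each box by a
configuration whose four arms are eventually standard; this is possible by matching and
splicing. We use $0$ for the trivial box. Let $w$ bound the widths of these strings and the
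sizes of the central parts. Put
$$k=d^2+6,\qquad m=k+c+d^2+10,$$
and let $L>8(m+w+c)$ be a multiple of twice each period.

From now on \emph{vertices}, \emph{edges} and \emph{faces} are those of the lattice $L\Z^2$.
The \emph{skeleton} is the set of sites on the edges. For a flat connection $g$, let
$x^g\in X$ be obtained by placing the chosen boxes at the centres of the faces. Each edge
$e$ is then crossed at its midpoint by the standard string of class $g_e$.

The \emph{hole} at a vertex $v$ consists of the sites of the skeleton within distance $k$ of
$v$; it is a thin cross. The \emph{cut} of an edge is its part outside the holes. A plaquette,
or a move at it, is \emph{free} if it meets no hole. A free plaquette either meets a cut, or
misses the skeleton. We speak accordingly of \emph{cut moves} and \emph{face moves}.
Coordinates will be given for the edge from $(0,0)$ to $(L,0)$.

\subsection{Vertices}

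Let $B_v=v+[-m,m]^2$. We say that $x\in X$ is \emph{pinned} at $v$ if moves that miss the hole
at $v$ can make $x$ vanish on $B_v$. These moves preserve the condition. By localization it
depends only on $x|_{B_v^+}$.

\begin{lemma}\label{normal}
(i) If $x$ is pinned at both ends of $e$, then its word on $e$, extended by zeros, is a row
of a string. The class $g_e(x)$ of this string is unchanged by moves that miss the two holes.

(ii) If $x$ is pinned at all the vertices of finitely many faces, then $g=(g_e(x))$ is flat on
these faces, and free moves make $x$ agree with $x^g$ on their closures.
\end{lemma}

\begin{proof}
(i) Bring $x$ to a configuration $y$ that vanishes on the two squares $B_v$. Let
$I=[k+c+3,L-k-c-3]$. Glue $0$ into $y$ on $I\times[5,m-1]$ and on its mirror image. Between
the columns $0$ and $L$, each of these rows now has at most two non-zero letters, in fixed
columns. So two rows coincide above the edge, and two coincide below it. Periodic
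continuation gives a string $\hat y$, supported in $I^+$, that agrees with $y$ on
$[0,L]\times[-3,3]$.

Let $x'$ be obtained from $y$ by moves that miss the two holes. By localization, cut moves
of $e$ make $y$ agree with $x'$ on $e$. They apply equally to $\hat y$. Hence the word of $x'$
on $e$ is a row of a string equivalent to $\hat y$. By Lemma \ref{row}, the word determines
the class.

(ii) Let $y$ vanish on all the relevant squares $B_v$. By Lemma \ref{margin}, moves inside
$[k+2,L-k-2]\times[-3,3]$ make $\hat y$ agree with the standard string on the rows
$|t|\le2$. They are free, and they apply equally to $y$. These rectangles are disjoint for
distinct edges, so we can treat all edges at once. The configuration is then standard
within distance $2$ of the boundary of each face $f$.

Splice it along the boundary of $f$ with the four standard half-strings that leave $f$. This
exhibits the labels of $f$ as a box, so $g$ is flat by Proposition \ref{flat}. Finally, (E)
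applied to the rectangle of sites of $f$ at distance at least $3$ from its boundary gives face
moves that change the filling of $f$ to that of $x^g$.
\end{proof}

Let $Q_v$ be the diagonal projection onto the patterns on $B_v^+$ that are pinned at $v$. Let
$\A_v$ be the set of plaquettes that meet $B_v^+$. By (T) we have
$P_{\A_v}Q_vP_{\A_v}=\omega(Q_v)P_{\A_v}$, and $\omega(Q_v)>0$ because $0$ is pinned. Hence
$$\omega(Q_v)^{-1/2}\,Q_vP_{\A_v}$$
is a partial isometry. The \emph{vertex gate} is any unitary on $B_v^{+2}$ that extends it.

\subsection{Edges}

To each end of a cut and each adjacent face we attach a \emph{window}. For the end next to
$(k,0)$ and the face above, it is
$$W=[k-d^2,\,k+2]\times[1,2].$$
The others are obtained by symmetry. Let $D_e$ be the set of $x\in X$ such that
\begin{itemize}
\item the word of $x$ on the cut of $e$ is that of a standard string, and
\item on each of the four windows of $e$, face moves can make $x$ vanish.
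\end{itemize}
By localization, this condition depends only on the restriction of $x$ to
$T_e=[5,L-5]\times[-3,3]$. Let $Q_e$ be the corresponding projection. The rectangles $T_e$ are
pairwise disjoint. Let $\A_e$ be the set of free plaquettes that meet the cut of $e$, and put
$q_e=q_{\A_e,D_e}$.

\begin{lemma}\label{qe}
The function $q_e$ is invariant under free moves. If $x$ is pinned at the vertices of the two
faces adjacent to $e$, then $q_e(x)$ is positive and depends only on $g_e(x)$.
\end{lemma}

\begin{proof}
A free plaquette outside $\A_e$ either misses the skeleton or is disjoint from $T_e$. In both
cases its moves preserve $D_e$, so the first claim follows from Lemma \ref{corner}. Since
$q_e(x)$ depends only on $x|_{T_e}$, Lemma \ref{normal} gives $q_e(x)=q_e(x^g)$. The restriction
of $x^g$ to $T_e$ depends only on $g_e$, and $x^g\in D_e$.
\end{proof}

The vectors $q_e^{-1/2}Q_ev_c$, for the $\A_e$-classes $c$ with $q_e>0$, are orthonormal. The
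\emph{edge gate} is any unitary on $T_e$ such that
\begin{equation}\label{edgegate}
v_c\longmapsto q_e^{-1/2}\,Q_e\,v_c
\end{equation}
for these classes.

\subsection{Faces}

Being pinned at $v$ is a joint condition on four faces. We now show that, after the edge gates,
it no longer couples them. The obstacle is that (E) says nothing about free moves when the disc
is adjacent to a hole. The next lemma removes it by using translation invariance.

\begin{lemma}\label{tip}
Let $u\in X$ vanish on $[5,k+3]\times[1,3]$, except possibly at the sites $(i,1)$ with $i>k$.
Suppose that face moves can make $u$ vanish on $W$. Then face moves inside
$[5,k+3]\times[1,3]$ can make $u$ vanish on $[5,k+1]\times\{1\}$.
\end{lemma}

The point is that column $5$ is included, although it lies outside $W$: nothing is left behind
along the hole.

\begin{proof}
Let $y$ be obtained from $u$ by face moves that meet $W$, with $y=0$ on $W$. For $6\le j\le k$,
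localize these moves to the half-plane to the right of column $j$. We get a configuration $y_j$
that is connected to $u$ by moves in the columns $\ge j$. It agrees with $y$ to the right of column
$j$, and with $u$ to the left. In particular $y_j$ vanishes on $[5,k+2]\times[1,2]$ outside column $j$.

There are $d^2+1$ values of $j$. Hence, for some $j<j'$, column $j$ of $y_j$ and column $j'$ of
$y_{j'}$ agree on the rows $1$ and $2$. Let $\tau$ be the translation by $j'-j$ to the right. Then
$\tau y_j=y_{j'}$ on $[j',k+2]\times[1,2]$.

Now $\tau y_j$ is connected to $\tau u$ by moves in the columns $\ge j'$ and the rows $\ge1$, and
$\tau u$ vanishes on $[j',k+1]\times\{1\}$. By localization, moves inside $[j',k+2]\times[1,2]$ make
$\tau y_j$ vanish on that segment. Apply the same moves to $y_{j'}$.
\end{proof}

Let $f$ be a face with flat boundary labels $g$. Let $Y_f(g)$ be the set of admissible fillings of
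the interior of $f$, with the boundary of $x^g$, such that
\begin{enumerate}
\item[(a)] on each of the eight windows in $f$, face moves can make the filling vanish;
\item[(b)] face moves take the filling to one that differs from $x^g$ only at sites covered by
plaquettes of the sets $\A_e$.
\end{enumerate}
It contains the filling of $x^g$.

\begin{lemma}\label{face}
(i) Let $x$ be pinned at the vertices of $f$ and lie in $D_e$ for the four edges of $f$. Then its
filling of $f$ belongs to $Y_f(g)$, where $g=(g_e(x))$.

(ii) Two elements of $X$ that agree outside the interior of $f$, and whose fillings belong to
$Y_f(g)$, are connected by free moves.
\end{lemma}

\begin{proof}
(i) Condition (a) is part of the definition of $D_e$. By Lemma \ref{normal}, free moves make $x$
agree with $x^g$ on $f$. By Lemma \ref{classes} (ii) we can perform the face moves first and the cut
moves last. This gives (b).

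(ii) It is enough to connect each filling in $Y_f(g)$ to that of $x^g$. Apply (b). Since face moves
preserve (a), we can then apply Lemma \ref{tip} at each of the eight windows. The filling now differs
from $x^g$ only in the disc
$$\big([5,L-5]\times[2,3]\big)\cup\big([k+2,L-k-2]\times\{1\}\big)$$
and in its three analogues along the other edges. No plaquette meets two of these discs, so we may
restore $x^g$ on one disc at a time without leaving $X$. Every plaquette that meets one of them is
free, and (E) finishes the proof.
\end{proof}

Any two fillings with the same boundary are connected by moves in the closure of $f$, by (E). So the
vector
$$\sum_{y\in Y_f(g)}r(x^g,y)\ket y$$
depends only on the labels of $f$. Let $\varphi_f(g)$ be its normalization. Distinct standard strings
have distinct words on an edge, by Lemma \ref{row}. The \emph{face gate} reads $g$ from the boundary
of $f$, and applies to the interior a unitary that takes $\varphi_f(g)$ to $\ket0$.

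Our circuit consists of the vertex gates, the edge gates and the face gates, in this order. A last
layer converts the standard word on each edge $e$ into a register $\ket{g_e}$ and zeros. All gates
have range $O(L)$, and the depth is bounded.

\subsection{The resulting state}

Let $g$ and $g'$ be flat connections related by finitely many gauge transformations. Then $x^g$ and
$x^{g'}$ differ at finitely many sites, and we can put
\begin{equation}\label{theta}
\theta(g,g')=\frac{r(x^g,x^{g'})}{|r(x^g,x^{g'})|}.
\end{equation}
Clearly $\theta(g,g')\theta(g',g'')=\theta(g,g'')$. If $g'$ is a gauge transform of $g$ at one vertex
$v$, then (E) shows that $\theta(g,g')$ depends only on the labels of the four faces at $v$.

\begin{lemma}\label{uniform}
Let $e$ be the edge from $v$ to $v'=v+(L,0)$. For $h\in G$, let $\pi_h$ be the corner function of
$\A_v$ and of the set of configurations pinned at $v$ and $v'$ with $g_e=h$. If $x$ is pinned at the
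vertices of the four faces at $v$, then $\pi_h(x)$ is independent of $h$.
\end{lemma}

\begin{proof}
By Lemmas \ref{corner} and \ref{normal} (i), $\pi_h$ is invariant under all moves that miss the hole
at $v'$. On configurations pinned at $v'$, it depends only on the restriction to $B_v^{+2}\cup e$. For
$a\in G$ let $z_a=x^g$, where $g$ is the gauge transform at $v$ of the trivial connection with $g_e=a$.
Lemma \ref{normal} (ii) gives $\pi_h(x)=\pi_h(z_a)$ for $a=g_e(x)$.

The configuration $z_a$ is a closed string around $v$, supported within distance $L/2+w$ of $v$. By (E)
it is connected to $0$ by moves that miss the hole at $v'$. Hence $\pi_h(z_a)=\pi_h(0)$.

On the other hand, $y\mapsto y\sqcup z_a$ is a bijection from the $\A_v$-class of $0$ onto that of $z_a$.
It preserves the weights and the property of being pinned. For pinned $y$, the string in the proof of
Lemma \ref{normal} (i) can be taken within distance $m+10$ of the column of $v$, since $y$ vanishes
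further to the right. So $g_e(y\sqcup z_a)=g_e(y)\,a$, and $\pi_h(z_a)=\pi_{ha^{-1}}(0)$. As $a$ is
arbitrary, $\pi_h(0)$ does not depend on $h$.
\end{proof}

\begin{prop}\label{main}
The circuit takes $\omega$ to the product of zeros with a state of the edge registers. This state is
supported on flat connections, and it is fixed by the unitary $\ket g\mapsto\theta(g,g')\ket{g'}$ of
every gauge transformation.
\end{prop}

\begin{proof}
Fix a large square $\Q$ of faces. Let $\psi$ be the normalization of $P_\A\ket0$, where $\A$ consists of
the plaquettes of a much larger square. We apply to $\psi$ the vertex gates of all faces that touch $\Q$,
and the edge and face gates of $\Q$. By (T), the result agrees well inside $\Q$ with the image of $\omega$.

The vertex gates give $\psi_1=\prod_v\omega(Q_v)^{-1/2}Q_v\psi$. This vector is fixed by each $P_{\A_e}$,
because free moves preserve pinning. By Lemma \ref{qe} and \eqref{edgegate}, the edge gates then give
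$$\psi_2=\prod_eq_e^{-1/2}Q_e\,\psi_1=\sum_x\mu(x)\psi(x)\ket x,$$
where $\mu\ge0$ is the product of all the diagonal factors. The labels are constant on the
$\A_e$-classes that occur, so they have the same distribution in $\psi_1$ and in $\psi_2$.

Suppose that $\mu(x)\neq0$, and vary the filling of one face $f$ of $\Q$. By Lemma \ref{face} (i), $\mu$
vanishes on the fillings outside $Y_f(g)$. It is constant on $Y_f(g)$: the conditions $D_e$ hold by (a),
while pinning and the functions $q_e$ are preserved by Lemma \ref{face} (ii). In view of \eqref{ratio}, the
face is therefore in the state $\varphi_f(g)$. After the remaining gates, and omitting zeros, we obtain
$$\sum_{g,z}\gamma(g,z)\ket g\ket z .$$
Here $g$ runs over the flat connections on $\Q$ and $z$ over the patterns outside $\Q$. The coefficient
$\gamma(g,z)$ is $\mu(x^gz)\psi(x^gz)$ times a positive function of $g$.

Let $g'$ be a gauge transform of $g$ at a vertex $v$ well inside $\Q$. The configurations $x^gz$ and
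$x^{g'}z$ satisfy the same conditions at vertices and edges. By Lemma \ref{qe} and \eqref{ratio},
$$\gamma(g',z)=\rho\,\theta(g,g')\,\gamma(g,z),$$
with $\rho>0$ independent of $z$.

It remains to see that $g$ and $g'$ have the same probability in $\psi_1$, for then $\rho=1$ whenever they
occur. Apply the vertex gate at $v$ last. Just before it, the state is a combination of vectors $v_c$ for
$\A_v$-classes $c$. The labels of the edges not incident to $v$ are constant on each class. By flatness, these
labels and $g_e$ determine $g$, where $e$ is as in Lemma \ref{uniform}. That lemma says that all values of
$g_e$ have the same weight in $Q_vv_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stoq}]
Condition (E) holds by Lemma \ref{tools} (iv). The vectors $v_c$ can be taken positive, so $\theta=1$. The
state in Proposition \ref{main} is therefore $\omega_G$.
\end{proof}

\section{Cocycles}\label{coc}

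\subsection{Local cocycles}

Let $s$ range over the $G$-valued functions on the vertices. A \emph{local cocycle} is a $U(1)$-valued
function $\theta(s,s')$, defined when $s$ and $s'$ differ at finitely many vertices, with two properties.
First, $\theta(s,s')\theta(s',s'')=\theta(s,s'')$. Second, if $s$ and $s'$ differ only at $v$, then
$\theta(s,s')$ depends only on their values on the four faces at $v$. These are Markov cocycles in the
language of \cite{CM}. They form a group $\M$, on which $G$ acts by left multiplication of $s$. The function
\eqref{theta} is an element of $\M^G$.

For $j=0,1,2$, let $\C^j$ be the product, over the $j$-cells $\sigma$, of the groups of $U(1)$-valued
functions of the values of $s$ at the vertices of $\sigma$. The cellular coboundary makes $\C^\bullet$ a
complex of $G$-modules. Define $\varepsilon:\C^2\to\M$ by
$$\varepsilon(\phi)(s,s')=\prod_f\phi_f(s')/\phi_f(s).$$
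For a homogeneous $3$-cocycle $\alpha:G^4\to U(1)$, put
\begin{equation}\label{dw}
\phi^\alpha_f(s)=\frac{\alpha(s_{00},s_{10},s_{11},1)}{\alpha(s_{00},s_{01},s_{11},1)},
\end{equation}
where the $s_{ij}$ are the values at the corners of $f$. The next lemma is a descent argument of the kind
used in \cite{EN}.

\begin{lemma}\label{descent}
Each $\varepsilon(\phi^\alpha)$ lies in $\M^G$. Every element of $\M^G$ equals
$\varepsilon(\phi^\alpha)\varepsilon(\phi)$ for some $3$-cocycle $\alpha$ and some $G$-invariant $\phi\in\C^2$.
\end{lemma}

\begin{proof}
We claim that the sequence
$$1\to U(1)\to\C^0\to\C^1\to\C^2\xrightarrow{\ \varepsilon\ }\M\to1$$
is exact. For a finite set $T$ of vertices, let $F_T$ be the group of functions of $s|_T$ that equal $1$
whenever some $s_v$, $v\in T$, equals $1$. By M\"obius inversion, the functions attached to a cell $\sigma$
form the product of the $F_T$ over the sets $T$ of vertices of $\sigma$.

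This splits $\C^\bullet$ as a complex of abelian groups. The factor $T=\emptyset$ is the cellular cochain
complex of the plane, with cohomology $U(1)$ in degree $0$. For $T\ne\emptyset$, the factor is the complex of
the cells that contain $T$, with coefficients in $F_T$. These cells form the open star of a vertex, an edge or
a face. The cohomology is thus $F_T$ in degree $2$, and it is given by the product over the faces.

Apply M\"obius inversion also to $s\mapsto\theta(1,s)$, for finitely supported $s$. By locality this function
determines $\theta$, and its component in $F_T$ is trivial unless any two points of $T$ lie on a common face,
that is, unless $T$ lies in a face. So $\M$ is the product of these $F_T$, $T\neq\emptyset$, and the claim follows.

The group $G$ acts freely on the values of $s$ on any cell. Hence each $\C^j$ is coinduced, and has no
cohomology in positive degrees. The connecting maps give
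$$\M^G/\varepsilon\big((\C^2)^G\big)\simeq H^3(G,U(1)).$$
Now replace the last argument in \eqref{dw} by a variable $h_0\in G$. Consider also the families
$\alpha(s_v,s_w,h_0,h_1)$ on the edges, $\alpha(s_v,h_0,h_1,h_2)$ on the vertices, and the constant
$\alpha(h_0,h_1,h_2,h_3)$. These are homogeneous cochains of $G$ with values in $\C^2$, $\C^1$, $\C^0$ and
$U(1)$. The cocycle identity for $\alpha$ says that the group coboundary of each is the image of the next, up to
inversion; in the first step the contributions of the diagonals cancel. So $\varepsilon(\phi^\alpha)$ is
invariant and corresponds to $[\alpha]^{\pm1}$, with a sign independent of $\alpha$.
\end{proof}

\subsection{The twisted case}

Let $\omega_{G,\alpha}$ be the state supported on flat connections and fixed by the twisted gauge
transformations $\ket g\mapsto\varepsilon(\phi^\alpha)(g,g')\ket{g'}$. It is the ground state of the
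Dijkgraaf--Witten, or twisted quantum double, model \cite{DW,HWW}. It is unique because that model satisfies
TQO-2; see \cite{QW}.

\begin{theorem}\label{twisted}
Let $H$ be a translation invariant commuting Hamiltonian on $\Z^2$ that satisfies \emph{(T)}, \emph{(P)} and
\emph{(E)}. Then its ground state is circuit equivalent to $\omega_{G,\alpha}$, on a sublattice of $\Z^2$, for a
finite group $G$ and a $3$-cocycle $\alpha$. Conversely, every $\omega_{G,\alpha}$ is the ground state of such a
Hamiltonian.
\end{theorem}

\begin{proof}
Apply Proposition \ref{main}, and write $\theta=\varepsilon(\phi^\alpha)\varepsilon(\phi)$ as in Lemma
\ref{descent}. Being invariant, $\phi_f$ is a function of the labels of the edges of $f$. The diagonal gates
$\phi_f^{-1}$ form a circuit of finite depth, which replaces $\theta$ by $\varepsilon(\phi^\alpha)$. The resulting
state is $\omega_{G,\alpha}$. The converse is checked in Subsection \ref{exdw}.
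\end{proof}

\section{Examples}\label{ex}

\subsection{Twisted quantum doubles}\label{exdw}

Take as terms the projections onto flatness of each face, and, for each vertex, the average of the twisted gauge
transformations multiplied by the flatness projections of its four faces. They commute, and (T) holds \cite{QW}.

Finitely supported gauge transformations act freely on the connections of the plane. So along a closed history
the transformations at each vertex multiply to $1$. The twisted transformations at a vertex form a representation
of $G$, and those at distinct vertices commute. Hence the phases along the history multiply to $1$, which is (P).
Two flat connections that agree outside a disc differ by a gauge transformation supported near the disc, which is (E).

That these phases are free of the sign problem is the observation of \cite{Sh}. Theorem \ref{twisted} shows that
there are no others in the class considered here.

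\subsection{CSS codes}

Let $S=\Z/n$, and let $H$ be a translation invariant stabilizer Hamiltonian each of whose generators is either
diagonal or a product of shifts. The projection onto the fixed vectors of such a generator is non-negative. Hence
Theorem \ref{stoq} applies as soon as (T) holds. For prime $n$ this recovers the CSS case of \cite{BDP,Ha}; the proof
given here is the same for every $n$.

\subsection{A model that is not locally ergodic}

In Wen's plaquette model \cite{W}, the stabilizer of a plaquette flips the two qubits of one diagonal and measures
the other two. All configurations are admissible. A finite product of stabilizers is diagonal only if each occurs an
even number of times, so (P) holds. However, a move flips an even number of qubits on each diagonal line, so (E)
fails. Thus (E) does not follow from (T) and (P). This model is nevertheless in the phase of the toric code, and we
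do not know whether Theorem \ref{twisted} remains true without (E).

\end{document}
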